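\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Non-uniqueness of asymptotically free solutions]
{Non-Uniqueness of Asymptotically Free Solutions\\
for Mass-Subcritical Nonlinear Schr\"odinger Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
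We consider the final-state problem for
\[
\ii\partial_tu=-\Delta u+\kappa\abs u^pu,\qquad x\in\R^d,\quad d\geq2,
\]
in the whole range $2/d<p<4/d$ between the long-range and mass-critical powers, and for both signs of $\kappa$. We prove that a solution is not determined by its scattering state. For every state in a dense subset of $H^1$, a continuum of distinct finite-energy solutions scatter to that state in $H^1$. When $p<4/(d+2)$, the solutions, the state and the convergence are all in the weighted space $\Sigma$. Thus the wave operator is not single-valued on $L^2$ or $H^1$, and the Cazenave--Weissler exponent for wave operators on $\Sigma$ is optimal. The states are chosen so that the phase still to be accumulated on the nonlinear clock stays of order one, at all large times, at velocities of size $t^{-1/2}$. There the solutions follow a linearly unstable self-similar wave.
\end{abstract}

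\maketitle

\section{Introduction and history}

The subject of this paper is the final-state problem
\begin{equation}\label{eq:nls}
\begin{cases}
\ii\partial_tu=-\Delta u+\kappa\abs u^pu,\\[0.3em]
\ee^{-\ii t\Delta}u(t)\longrightarrow u_+\quad\text{as }t\to\infty,
\end{cases}
\end{equation}
where $x\in\R^d$, $\kappa\in\{+1,-1\}$, and $2/d<p<4/d$. In this range the Cauchy problem is globally well posed in $L^2$ \cite{Tsutsumi}. The lower endpoint is the long-range threshold, at which ordinary scattering breaks down \cite{Barab}. If \eqref{eq:nls} has exactly one solution for every $u_+$ in a given space, then $u_+\mapsto u(0)$ is the wave operator on that space.

For localized states there is a perturbative theory. Cazenave and Weissler \cite{CW} constructed the wave operator on $\Sigma=\{f\in H^1:xf\in L^2\}$ when also $p>4/(d+2)$. Ginibre, Ozawa and Velo \cite{GOV} and Nakanishi and Ozawa \cite{NO} treated other weights $\abs x^s$ and endpoint cases. These constructions require $s\geq2/p-d/2$, which is the scaling condition. The final-state problem in weighted spaces is also the subject of the recent paper \cite{GSWY}. In the other direction, every defocusing solution with datum in $\Sigma$ has a scattering state, with convergence in $L^2$ by Tsutsumi and Yajima \cite{TY} and in $H^1$ by Burq, Georgiev, Tzvetkov and Visciglia \cite{BGTV}.

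Without weights the problem is supercritical at $t=\infty$. Nakanishi \cite{Nakanishi} nevertheless proved, for $d\geq3$, that \eqref{eq:nls} has a solution for every $u_+$ in $L^2$ or $H^1$. See Holmer and Tzirakis \cite{HT} for $d=2$. The proof is by compactness and leaves uniqueness open. Murphy \cite{Murphy} and Nakanishi and Yamamoto \cite{NY} obtained uniqueness in an auxiliary space-time class for randomized states, in part of the range of $p$. Lee \cite{Lee} showed that the scattering maps have limited regularity in the $L^2$ topology. To our knowledge, it has remained unknown whether two different solutions can have the same scattering state.

Theorems~\ref{thm:energy} and~\ref{thm:sigma} show that they can, for every $d\geq2$, every $2/d<p<4/d$, and both signs. The states in our examples are smooth and carry every weight $\abs x^s$ with $0\leq s<2/p-d/2$. In particular, the wave operator on $\Sigma$ is not single-valued for $2/d<p<4/(d+2)$. The one-dimensional case is not treated.

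Our starting point is the nonlinear clock of Cho and Lee \cite{CL}, who study small one-dimensional solutions near the cubic power. They pass to the self-similar amplitude and remove a phase that is the product of an explicit clock and a power of the asymptotic profile $W$. Even for a short-range power, where the clock saturates, one must keep track of the time left on it, because its effect on the phase need not be small. For \eqref{eq:nls}, the phase still to be accumulated after time $t$ along the ray $x=2tv$ is a constant multiple of
\[
t^{-b}\abs{W(v)}^p,\qquad b=\frac{dp}2-1.
\]
In \cite{CL} this quantity fails to be small because $b$ tends to zero. Here $b$ is fixed, and we take $\abs{W(v)}^p$ proportional to $\abs v^{-2b}$ near $v=0$. This singularity is square integrable exactly when $p<4/d$. The remaining phase is then a function of $t\abs v^2$, and the region $t\abs v^2\lesssim1$ never becomes linear. We show that in this region a solution can retain information that is absent from $W$.

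\subsection{Analytic ingredients and organization}

In the region $t\abs v^2\lesssim1$ we use an exact radial self-similar solution. Its profile equation contains a parameter $h>0$ and becomes the nonlinear Helmholtz equation at $h=0$. We prove that a suitable radial Helmholtz wave has an unstable eigenvalue, and we carry this eigenvalue to $h>0$ by a decay estimate that is uniform down to $h=0$. In the region $t\abs v^2\gg1$ we iterate the phase removal, which allows us to cut the self-similar solution down to finite mass. A Lyapunov--Perron argument then gives a curve of exact solutions.

Several ideas come from elsewhere. Deducing non-uniqueness from an unstable self-similar solution is the strategy of Jia and \v Sver\'ak \cite{JS}, carried out for forced fluid equations by Vishik \cite{Vishik} and by Albritton, Bru\'e and Colombo \cite{ABC}. Radial nonlinear Helmholtz waves are studied in \cite{MMP}. The instability used here is of the transverse type going back to Zakharov and Rubenchik \cite{ZR}. We detect it through the classical relation between singular values and antilinear eigenvalues of complex symmetric operators; see \cite{GP}. The use of nowhere vanishing profiles to handle a non-smooth power follows Cazenave and Naumkin \cite{CN}.

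Sections~\ref{sec:profile} and~\ref{sec:mode} construct the self-similar solution and its unstable mode. Section~\ref{sec:phase} constructs the approximate solution, and Section~\ref{sec:exact} corrects it. The theorems are deduced in Section~\ref{sec:proofs}.

\section{Main results}

\subsection{Notation and function spaces}

Throughout, $d\geq2$, $2/d<p<4/d$, and $\kappa=\pm1$ are fixed. We write $F(z)=\abs z^pz$ and denote by $F'(z)$ its real derivative. Set
\begin{equation}\label{eq:exponents}
b=\frac{dp}2-1,\qquad \gamma=\frac1p-\frac d4,\qquad \nu=4\gamma,\qquad \sigma=d-\frac2p.
\end{equation}
Then $0<b<1$, $0<\nu<d$, $2\sigma=d-\nu$, and $\sigma p=2b$. The condition $p<4/(d+2)$ is equivalent to $\gamma>1/2$. We use the unitary Fourier transform, the abbreviation $\norm\cdot_r$ for the $L^r(\R^d)$ norm, and the Galilean field $J(t)=x+2\ii t\nabla=\ee^{\ii t\Delta}x\ee^{-\ii t\Delta}$.

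Let $q=4(p+2)/(dp)$. A solution of the differential equation in \eqref{eq:nls} always belongs to $C_tL^2\cap L^q_{t,\mathrm{loc}}L^{p+2}$. Every datum in $L^2$, at any initial time, generates a unique global solution, which depends continuously on the datum. If the datum is in $H^1$ or $\Sigma$, the solution is continuous with values in that space. For these facts and the Strichartz estimates, see \cite{Tsutsumi,Cazenave}.

\subsection{The amplitude and the nonlinear clock}

As in \cite{CL}, the amplitude $a$ of a function $u$ is defined by
\begin{equation}\label{eq:amplitude}
u(t,x)=(2t)^{-d/2}\ee^{\ii\abs x^2/4t}a\Bigl(t,\frac x{2t}\Bigr).
\end{equation}
The amplitudes of $\nabla u$, of $Ju$, and of $(\ii\partial_t+\Delta)u-\kappa F(u)$ are, respectively,
\begin{equation}\label{eq:dictionary}
\ii va+\frac{\nabla a}{2t},\qquad \ii\nabla a,\qquad
\mathcal E[a]:=\ii\partial_ta+\frac{\Delta a}{4t^2}-\kappa(2t)^{-1-b}F(a).
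\end{equation}
The explicit formula for the free propagator gives
\begin{equation}\label{eq:fourier}
\mathcal F\bigl[\ee^{-\ii t\Delta}u(t)\bigr]=\ee^{\ii\pi d/4}\ee^{\ii\Delta/4t}a(t),
\end{equation}
and $\ee^{\ii\Delta/4t}$ tends strongly to the identity. The clock of $\mathcal E$ is $P(t)=(1-t^{-b})/b$, and the time left on it is $P(\infty)-P(t)=t^{-b}/b$.

\subsection{Main non-uniqueness theorems}

Given $c_*\in\C\setminus\{0\}$ and $\beta>0$, call $u_+$ \emph{admissible} if $\widehat u_+=\ee^\phi$ for some $\phi\in C^\infty(\R^d\setminus\{0\};\C)$, and
\begin{equation}\label{eq:admissible}
\widehat u_+(\xi)=c_*\abs\xi^{-\sigma+\ii\beta}\ \text{ for small }\abs\xi,
\qquad
\widehat u_+(\xi)=\ee^{-\abs\xi}\ \text{ for large }\abs\xi.
\end{equation}
An admissible state lies in $H^k$ for all $k$, and $\abs x^su_+\in L^2$ for $0\leq s<d/2-\sigma=2/p-d/2$.

\begin{theorem}\label{thm:energy}
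Let $d\geq2$, $2/d<p<4/d$, and $\kappa=\pm1$. There exist $c_*\neq0$ and $\beta>0$ with the following property. For every admissible $u_+$ there are $\theta_0>0$ and solutions $u^\theta\in C(\R;H^1)$, $\abs\theta\leq\theta_0$, such that $\theta\mapsto u^\theta(0)$ is injective and continuous into $L^2$, and
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\norm{\ee^{-\ii t\Delta}u^\theta(t)-u_+}_{H^1}=0
\qquad\text{for every }\theta.
\end{equation}
If $u_+$ is radial, then $u^\theta(0)$ is not radial for $\theta\neq0$.
\end{theorem}

\begin{theorem}\label{thm:sigma}
If $d\geq3$ and $2/d<p<4/(d+2)$, then in Theorem~\ref{thm:energy} one has $u_+\in\Sigma$ and $u^\theta\in C(\R;\Sigma)$, and \eqref{eq:main} holds in the norm of $\Sigma$.
\end{theorem}

\begin{corollary}\label{cor:dense}
The states for which \eqref{eq:nls} has a continuum of solutions are dense in $H^1$ and in $L^2$. Every neighborhood of zero in $H^1$ contains two distinct initial data with the same scattering state. If $p<4/(d+2)$, so does every neighborhood of zero in $\Sigma$.
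\end{corollary}

\subsection{The self-similar solution and its truncation}

The proofs rest on three propositions. For $h\geq0$ consider the radial profile equation
\begin{equation}\label{eq:profile}
\mathcal L_hR=\kappa F(R),\qquad
\mathcal L_h:=\partial_r^2+\frac{d-1}r\partial_r+1+h^2r^2-\ii\nu h.
\end{equation}

\begin{proposition}\label{prop:selfsimilar}
There exist $h>0$ and a solution $R\in C^2([0,\infty))$ of \eqref{eq:profile} with $R'(0)=0$ such that
\begin{equation}\label{eq:ustar}
u_*(t,x)=(4ht)^{-1/p}\,t^{-\ii/4h}\,\ee^{\ii\abs x^2/8t}R\Bigl(\frac{\abs x}{\sqrt{4ht}}\Bigr)
\end{equation}
satisfies $(\ii\partial_t+\Delta)u_*=\kappa F(u_*)$ for $t>0$, and the following hold with $\beta=1/(2h)$.
\begin{enumerate}
\item[(i)] One has $\abs R+\langle r\rangle^{-1}\abs{R'}\leq C\langle r\rangle^{-\sigma}$, and $\ee^{-\ii hr^2/2}r^{\sigma-\ii\beta}R(r)$ has a nonzero limit as $r\to\infty$.
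\item[(ii)] The linearized equation
\begin{equation}\label{eq:linearized}
(\ii\partial_t+\Delta)w=\kappa F'(u_*)w
\end{equation}
has a solution $w_*\in C([1,\infty);L^2)$, odd in $x_2$, with $w_*(1)\neq0$ and $\norm{w_*(t)}_2\leq Ct^{-\gamma-\eta_*}$ for some $\eta_*>0$.
\end{enumerate}
\end{proposition}

The amplitude of $u_*$ is
\begin{equation}\label{eq:astar}
a_*(t,v)=2^{d/2}(4h)^{-1/p}\,t^{(\sigma-\ii\beta)/2}\,\ee^{-\ii hr^2/2}R(r),\qquad r=\sqrt{t/h}\,\abs v.
\end{equation}
By (i), it converges for $v\neq0$ to a function of the form
\begin{equation}\label{eq:Wstar}
W_*(v)=\ee^{-\ii\pi d/4}c_*\abs v^{-\sigma+\ii\beta},\qquad c_*\neq0.
\end{equation}
This defines the constants of Theorem~\ref{thm:energy}. In the next two statements, $A$ denotes $-\ii\nabla$, and it may also denote $J(t)$ if $\gamma>1/2$.

\begin{proposition}\label{prop:approximate}
Let $u_+$ be admissible. There exist $t_0\geq1$, $m>\gamma$, $\epsilon_0>0$, and $U\in C([t_0,\infty);L^2)$, of class $C^1$ in $(t,x)$ and radial if $u_+$ is radial, such that $\mathcal R:=(\ii\partial_t+\Delta)U-\kappa F(U)$ satisfies
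\begin{gather}
\norm{U(t)-u_*(t)}_\infty\leq Ct^{-d/2},\qquad \norm{\mathcal R(t)}_2\leq Ct^{-1-m},\label{eq:U-basic}\\
\norm{AU(t)}_2+t^{d/4}\norm{AU(t)}_\infty\leq C,\qquad \norm{A\mathcal R(t)}_2\leq Ct^{-1-\epsilon_0}.\label{eq:U-field}
\end{gather}
Moreover, $\ee^{-\ii t\Delta}U(t)\to u_+$ in $H^1$, and in $\Sigma$ if $\gamma>1/2$.
\end{proposition}

\begin{proposition}\label{prop:family}
Let $U$ be as in Proposition~\ref{prop:approximate}. There exist $t_1\geq t_0$, $\theta_0>0$, and solutions $u^\theta=U+w^\theta$ on $[t_1,\infty)$, $\abs\theta\leq\theta_0$, such that $\theta\mapsto u^\theta(t_1)$ is injective and continuous into $L^2$, and
\[
\norm{w^\theta(t)}_2+\norm{Aw^\theta(t)}_2\longrightarrow0\qquad(t\to\infty).
\]
For $\theta\neq0$, the function $w^\theta(t_1)$ is not even in $x_2$.
\end{proposition}

\section{Uniform estimates for the profile equation}\label{sec:profile}

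We solve \eqref{eq:profile} first at $h=0$ and then for small $h$. The problem with $R(0)=\alpha$ and $R'(0)=0$ is equivalent to a Volterra equation with a locally Lipschitz nonlinearity. It is therefore locally solvable, and the solution depends continuously on $(\alpha,h)$ in $C^1$ on compact intervals of existence.

\subsection{The similarity equation}

\begin{lemma}\label{lem:similarity}
Let $h>0$, $\ell=\sqrt{4ht}$, $z=x/\ell$, and $\tau=(\log t)/(4h)$. If
$u=\ell^{-2/p}\ee^{\ii h\abs z^2/2-\ii\tau}Z(\tau,z)$, then
\[
(\ii\partial_t+\Delta_x)u=\ell^{-2-2/p}\ee^{\ii h\abs z^2/2-\ii\tau}
\bigl(\ii\partial_\tau+\Delta_z+1+h^2\abs z^2-\ii\nu h\bigr)Z.
\]
\end{lemma}

\begin{proof}
Since $\ell\ell'=2h$ and $\tau'=\ell^{-2}$, the rescaling turns $\ell^2(\ii\partial_t+\Delta_x)$ into $\ii\partial_\tau+\Delta_z-2\ii h(z\cdot\nabla+2/p)$. Conjugation by $\ee^{\ii h\abs z^2/2}$ turns this into $\ii\partial_\tau+\Delta_z+h^2\abs z^2+\ii h(d-4/p)$. The factor $\ee^{-\ii\tau}$ adds the constant $1$.
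\end{proof}

In particular, \eqref{eq:ustar} solves the nonlinear equation whenever $R$ solves \eqref{eq:profile}.

\subsection{The Helmholtz limit}

Let $h=0$, and let $R$ be the real solution with $R(0)=\alpha>0$, where $\alpha<1$ if $\kappa=1$. Put
\[
G(y)=\frac{y^2}2-\frac{\kappa\abs y^{p+2}}{p+2},\qquad e_\alpha(r)=\frac12R'(r)^2+G(R(r)).
\]

\begin{lemma}\label{lem:helmholtz}
The solution is global, $\abs R\leq\alpha$, and $R^2+R'^2\leq Ce_\alpha$ with $C$ independent of $\alpha$. The energy $e_\alpha(r)$ decreases to zero as $r\to\infty$. For fixed $r>0$,
\[
\lim_{\alpha\uparrow1}e_\alpha(r)=G(1)>0\quad(\kappa=1),\qquad
\lim_{\alpha\to\infty}e_\alpha(r)=\infty\quad(\kappa=-1).
\]
\end{lemma}

\begin{proof}
We have $e_\alpha'=-(d-1)R'^2/r$, and $G$ is even and strictly increasing on an interval $[0,\alpha']$ with $\alpha'>\alpha$. Hence $\abs R\leq\alpha$, the solution is global, and $G(R)\geq pR^2/(2p+4)$.

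Since $\int_1^\infty R'^2r^{-1}\dd r<\infty$, there are $r_j\to\infty$ with $\int_{r_j}^{r_j+1}R'^2\to0$. A subsequence of $R(r_j+\cdot)$ converges in $C^1([0,1])$ to a constant solution of
\begin{equation}\label{eq:planar}
Y''+Y=\kappa F(Y)
\end{equation}
with $\abs Y\leq\alpha$. The only such constant is zero, so $e_\alpha\to0$.

For $\kappa=1$, the last assertion follows from continuous dependence, since $R\equiv1$ is a solution. For $\kappa=-1$ we use the Pohozaev identity
\[
\Bigl(r^de_\alpha+\frac{d-2}2r^{d-1}RR'\Bigr)'
=r^{d-1}\Bigl[R^2+\Bigl(\frac d{p+2}-\frac{d-2}2\Bigr)\abs R^{p+2}\Bigr],
\]
in which the coefficient of $\abs R^{p+2}$ is positive. For $\alpha\geq1$ the equation gives $\abs{R'(r)}\leq r\alpha^{p+1}$, so $R\geq\alpha/2$ on $[0,\alpha^{-p/2}]$. The integral of the right side over this interval is at least $c\alpha^{p+2-dp/2}$, which tends to infinity. Since $\abs{RR'}\leq e_\alpha$, the claim follows.
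\end{proof}

\subsection{Uniform decay}

\begin{lemma}\label{lem:uniform}
Fix $\alpha$ as above, and let $R_h$ solve \eqref{eq:profile} with $R_h(0)=\alpha$, $R_h'(0)=0$. There exist $h_0,c,C>0$ such that $R_h$ is global and $\abs{R_h(r)}\leq C\langle r\rangle^{-c}$ for $0\leq h\leq h_0$. Moreover, $R_h\to R_0$ uniformly as $h\to0$.
\end{lemma}

\begin{proof}
Write $R=R_h$ and set
\[
k=\sqrt{1+h^2r^2},\qquad s=\frac{hr}k\in[0,1),\qquad
\mathfrak m=\frac{d-1}r+\frac{k'}k=\frac{d-1+s^2}r,\qquad S=\frac{R'}k.
\]
The equation becomes
\[
R'=kS,\qquad S'=-\mathfrak mS-kR+\frac{\ii\nu h}kR+\frac\kappa kF(R).
\]
Put $N=\abs R^2+\abs S^2$ and
\[
E=N-\frac{2\kappa\abs R^{p+2}}{(p+2)k^2}+\frac{\mathfrak m}k\re(\overline RS).
\]
Differentiation gives
\[
E'=-\mathfrak mN+\frac{2\nu h}k\re(\ii R\overline S)
+\Bigl[\Bigl(\frac{\mathfrak m}k\Bigr)'-\frac{\mathfrak m^2}k\Bigr]\re(\overline RS)
+\frac\kappa{k^2}\Bigl[\frac{4k'}{(p+2)k}+\mathfrak m\Bigr]\abs R^{p+2}.
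\]
Since $0\leq s'\leq1/r$, the two brackets are $O(r^{-2})$ and $O(r^{-1})$, uniformly in $h$. The second term is at most $\nu sN/r$. Because $d\geq2$ and $\nu<d$,
\[
d-1+s^2-\nu s=(1-s)(d-1-s)+(d-\nu)s\geq c_0>0\qquad(0\leq s\leq1).
\]
Therefore
\[
rE'\leq-\bigl(c_0-Cr^{-1}-CN^{p/2}\bigr)N,\qquad \abs{E-N}\leq C\bigl(r^{-1}+N^{p/2}\bigr)N.
\]
There are thus $r_*,N_*>0$, independent of $h$, such that $N/2\leq E\leq2N$ and $rE'\leq-c_0E/4$ whenever $r\geq r_*$ and $N\leq N_*$.

By Lemma~\ref{lem:helmholtz} and continuous dependence, there is $r_1\geq r_*$ with $N(r_1)\leq N_*/8$ for all small $h$. A continuity argument gives $N(r)\leq4N(r_1)(r/r_1)^{-c_0/4}$ for $r\geq r_1$. This proves global existence and decay. Uniform convergence follows from this decay and convergence on compact intervals.
\end{proof}

\subsection{Asymptotic integration}

Now fix $h>0$ and $\beta=1/(2h)$. In the variable $r^2$, the equation $\mathcal L_hR=0$ has an irregular singularity of rank one at infinity, with distinct characteristic values $\pm\ii h/2$. By \cite[Chapter~7]{Olver}, it has solutions
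\begin{equation}\label{eq:Rpm}
R_\pm=\ee^{\pm\ii hr^2/2}r^{-d/2\pm(\nu/2+\ii\beta)}\bigl(1+O(r^{-2})\bigr),\qquad
R_\pm'=\pm\ii hrR_\pm\bigl(1+O(r^{-2})\bigr).
\end{equation}
Thus $\abs{R_+}\sim r^{-\sigma}$ and $\abs{R_-}\sim r^{-\sigma-\nu}$. Their Wronskian is a nonzero multiple of $r^{1-d}$.

\begin{lemma}\label{lem:integration}
Suppose that $D$ is of class $C^2$ and that, for some $\epsilon>0$ and all large $r$,
\[
\abs{\mathcal L_hD}\leq Cr^{-\epsilon}\abs D+Cr^{-\sigma-\nu}.
\]
Then $\abs D+r^{-1}\abs{D'}=O(r^{-\sigma})$, and $D/R_+$ has a limit. If the limit is zero, then $D^{(k)}=O(r^{k-\sigma-\mu})$ for $k=0,1,2$ and every $\mu<\nu$.
\end{lemma}

\begin{proof}
Write $(D,D')=c_+(R_+,R_+')+c_-(R_-,R_-')$ and $M=\abs{c_+}+r^{-\nu}\abs{c_-}$, so that $\abs D+r^{-1}\abs{D'}\leq Cr^{-\sigma}M$. Variation of constants and $d-\nu=2\sigma$ give
\begin{equation}\label{eq:variation}
\abs{c_+'}+r^{-\nu}\abs{c_-'}\leq Cr^{\sigma-1}\abs{\mathcal L_hD}\leq Cr^{-1-\epsilon}M+Cr^{-1-\nu}.
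\end{equation}
By Gr\"onwall's inequality, $M$ is bounded. Then \eqref{eq:variation} shows that $c_+$ converges and $r^{-\nu}c_-\to0$. Hence $D/R_+\to c_+(\infty)$.

Assume that $c_+(\infty)=0$ and $M=O(r^{-\mu})$ for some $0\leq\mu<\nu$. Integrate $c_+'$ from infinity and $c_-'$ from a fixed point. This gives $M=O(r^{-\mu'})$ whenever $0<\mu'\leq\mu+\epsilon$ and $\mu'<\nu$. Finitely many repetitions prove the cases $k=0,1$. The case $k=2$ follows from the bound on $\mathcal L_hD$.
\end{proof}

\begin{corollary}\label{cor:tail}
For $0<h\leq h_0$, the profile $R_h$ satisfies Proposition~\ref{prop:selfsimilar}\textup{(i)}.
\end{corollary}

\begin{proof}
Lemma~\ref{lem:integration} applies to $R=R_h$ by Lemma~\ref{lem:uniform}. If the limit were zero, the choice $\mu>\nu/2$ would give $r^{d-1}\abs{RR'}=O(r^{\nu-2\mu})\to0$. This contradicts the identity
\[
r^{d-1}\im(\overline RR')=\nu h\int_0^r\abs{R(\rho)}^2\rho^{d-1}\dd\rho.\qedhere
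\]
\end{proof}

\section{Instability of the self-similar solution}\label{sec:mode}

We choose $\alpha$ so that the Helmholtz wave is unstable, and then choose $h$. All operators in this section act on functions that are odd in $x_2$. Write
\[
\kappa F'(R_h)f=V_hf+Q_h\overline f,\qquad
V_h=\kappa\Bigl(1+\frac p2\Bigr)\abs{R_h}^p,\qquad Q_h=\kappa\frac p2\abs{R_h}^{p-2}R_h^2,
\]
with $Q_h=0$ where $R_h=0$. At $h=0$ the profile is real, and we put
\[
H=-\Delta-1+V_0,\qquad \omega=\frac p2\abs{R_0}^p=\kappa Q_0.
\]

\subsection{A transverse test function}

\begin{lemma}\label{lem:test}
There exist $\alpha$ as in Lemma~\ref{lem:helmholtz} and a real $f\in C_c^2(\R^d)$, odd in $x_2$, such that
\begin{equation}\label{eq:test}
\int\omega f^2\dd x>2\norm{Hf}_2\norm f_2.
\end{equation}
\end{lemma}

\begin{proof}
Fix $0<e_*<G(1)$ so small that $e_\alpha(r)\leq2e_*$ implies $\abs{V_0(r)}\leq1/2$ for every $\alpha$. Let $\alpha\uparrow1$ if $\kappa=1$, and $\alpha\to\infty$ if $\kappa=-1$. By Lemma~\ref{lem:helmholtz}, there are radii $r_\alpha\to\infty$ with $e_\alpha(r_\alpha)=e_*$. Along a subsequence, $R_0(r_\alpha+\cdot)$ converges in $C^1_{\mathrm{loc}}(\R)$ to a solution $Y$ of \eqref{eq:planar} with energy $e_*$. It lies on a closed orbit around zero, so $Y$ is periodic and nonzero. If $\mathbf e_1$ is the first coordinate vector, then
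\begin{equation}\label{eq:flat}
R_0(\abs{x+r_\alpha\mathbf e_1})\longrightarrow Y(x_1)\qquad\text{locally uniformly in }\R^d.
\end{equation}

Let $V_\infty=\kappa(1+p/2)\abs Y^p$, so that $\abs{V_\infty}\leq1/2$. Let $\varphi>0$ be the periodic ground state of $-\partial_1^2+V_\infty$. Its eigenvalue $\mu_0$ is at most $1/2$. The function
\[
g(x)=\varphi(x_1)\sin\bigl(\sqrt{1-\mu_0}\,x_2\bigr)
\]
satisfies $H_\infty g=0$, where $H_\infty=-\Delta-1+V_\infty(x_1)$. Take a radial $\chi\in C_c^\infty$ equal to one near zero, and set $g_M=\chi(\cdot/M)g$. For large $M$,
\[
\norm{g_M}_2\leq CM^{d/2},\qquad \norm{H_\infty g_M}_2\leq CM^{d/2-1},\qquad \int\abs{Y(x_1)}^pg_M^2\dd x\geq cM^d.
\]
Fix $M$ so large that $\frac p2\int\abs Y^pg_M^2>2\norm{H_\infty g_M}_2\norm{g_M}_2$. By \eqref{eq:flat}, the function $f=g_M(\cdot-r_\alpha\mathbf e_1)$ satisfies \eqref{eq:test} far enough along the subsequence.
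\end{proof}

This value of $\alpha$ is fixed from now on.

\subsection{An eigenvalue in the Helmholtz limit}

\begin{lemma}\label{lem:eigenvalue}
There exist $\lambda>0$ and $0\neq w\in H^2$, odd in $x_2$, with $Hw+Q_0\overline w=-\ii\lambda w$.
\end{lemma}

\begin{proof}
For $\lambda>0$ let $B_\lambda=\omega^{1/2}(H+\ii\lambda)^{-1}\omega^{1/2}$. Since $\omega$ vanishes at infinity, $B_\lambda$ is compact. It is norm continuous in $\lambda$, and $\norm{B_\lambda}\leq\norm\omega_\infty/\lambda$. Its imaginary part is $-\lambda\omega^{1/2}(H^2+\lambda^2)^{-1}\omega^{1/2}$. With $f$ from Lemma~\ref{lem:test}, it follows that
\[
\norm{B_\lambda}\geq\lambda\norm{\omega^{1/2}(H+\ii\lambda)^{-1}}^2
\geq\frac{\lambda\int\omega f^2}{\norm{Hf}_2^2+\lambda^2\norm f_2^2}.
\]
By \eqref{eq:test}, the supremum of the right side over $\lambda>0$ exceeds one. Hence $\norm{B_\lambda}=1$ for some $\lambda>0$.

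The operator $H$ is real and self-adjoint, so $\int g_1B_\lambda g_2=\int g_2B_\lambda g_1$. Consequently $g\mapsto B_\lambda\overline g$ is a compact symmetric operator of norm one for the real inner product $\re\int g_1\overline{g_2}$. One of $\pm1$ is therefore an eigenvalue. Multiplication by $\ii$ reverses the sign of an eigenvalue, so both are. Choose $g\neq0$ with $B_\lambda\overline g=-\kappa g$, and set
\[
w=-\kappa(H+\ii\lambda)^{-1}\omega^{1/2}\overline g.
\]
Then $\omega^{1/2}w=g$, so $w\neq0$ and $(H+\ii\lambda)w=-\kappa\omega\overline w$.
\end{proof}

\subsection{Persistence of the eigenvalue}

\begin{proof}[Proof of Proposition~\ref{prop:selfsimilar}]
The operator $H_h=-\Delta-h^2\abs z^2-1$ is essentially self-adjoint on $C_c^\infty$ by the Faris--Lavine theorem \cite[Section~X.5]{RS}. For $\im\zeta<0$ define, on pairs of functions,
\[
\mathcal H_h=\begin{pmatrix}H_h&0\\0&-H_h\end{pmatrix},\qquad
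\mathcal V_h=\begin{pmatrix}V_h&Q_h\\-\overline{Q_h}&-V_h\end{pmatrix},\qquad
\mathcal K_h(\zeta)=\mathcal V_h(\mathcal H_h-\zeta)^{-1}.
\]
By Lemma~\ref{lem:uniform}, $\mathcal V_h$ vanishes at infinity uniformly in $h$, and $\mathcal V_h\to\mathcal V_0$ in $L^\infty$.

Suppose that $f_j\rightharpoonup f$ and $\zeta_j\to\zeta$ with $\im\zeta<0$, and that either $h_j=h$ for all $j$ or $h_j\to h=0$. The functions $(\mathcal H_{h_j}-\zeta_j)^{-1}f_j$ are bounded in $L^2$, and in $H^2_{\mathrm{loc}}$ by elliptic regularity. Every weak limit $g$ solves $(\mathcal H_h-\zeta)g=f$. By Rellich's theorem, $\mathcal K_{h_j}(\zeta_j)f_j\to\mathcal K_h(\zeta)f$ strongly. Hence each $\mathcal K_h(\zeta)$ is compact, and $\mathcal K_h\to\mathcal K_0$ in operator norm, locally uniformly in $\zeta$.

By Lemma~\ref{lem:eigenvalue}, the pair $(w,\overline w)$ is an eigenvector of $\mathcal H_0+\mathcal V_0$ with eigenvalue $-\ii\lambda$. Thus $1+\mathcal K_0(-\ii\lambda)$ is not invertible. On the other hand, $1+\mathcal K_0(\zeta)$ is invertible for large $\abs{\im\zeta}$. By the analytic Fredholm theorem, it is invertible on the boundary of some disc with center $-\ii\lambda$ and radius less than $\lambda/2$. Suppose that $1+\mathcal K_h$ were invertible on the closed disc for a sequence $h\to0$. The inverses would be uniformly bounded on the boundary, and so at the center by the maximum principle. This is impossible in the limit.

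We may therefore fix $0<h\leq h_0$ with $\nu h<\lambda/4$ such that $\mathcal H_h+\mathcal V_h$ has an eigenvector $(f_1,f_2)$ with eigenvalue $\zeta$, $\im\zeta<-\lambda/2$. For $c\in\C$, the function
\[
Z(\tau)=\ee^{\nu h\tau}\Bigl(c\,\ee^{-\ii\zeta\tau}f_1+\overline{c\,\ee^{-\ii\zeta\tau}f_2}\Bigr)
\]
solves $\ii\partial_\tau Z=(H_h+\ii\nu h)Z+\kappa F'(R_h)Z$, and $\norm{Z(\tau)}_2\leq C\ee^{-\lambda\tau/4}$ for $\tau\geq0$. For $c=1$ or $c=\ii$ we have $Z(0)\neq0$. Lemma~\ref{lem:similarity} turns $Z$ into a solution $w_*$ of \eqref{eq:linearized} with $\norm{w_*(t)}_2=(4ht)^{-\gamma}\norm{Z(\tau)}_2$. This proves (ii) with $R=R_h$ and $\eta_*=\lambda/(16h)$. Part (i) is Corollary~\ref{cor:tail}.
\end{proof}

\section{Phase removal and the approximate solution}\label{sec:phase}

The solution $u_*$ has infinite mass. We change its asymptotic profile away from $v=0$, with an error that is smaller than the self-similar size $t^{-\gamma}$ in $L^2$.

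\subsection{Iterated phase removal}

Let $W=\ee^\phi$ with $\phi$ smooth on $\R^d\setminus\{0\}$. Assume that $W$ and all derivatives of $\phi$ of positive order are bounded outside every neighborhood of zero. For a complex phase $\Theta(t,v)$,
\[
\mathcal E[W\ee^\Theta]=W\ee^\Theta\bigl(\ii\partial_t\Theta+\mathcal M(\Theta)\bigr),
\]
where
\[
\mathcal M(\Theta)=\frac{\Delta(\phi+\Theta)+\nabla(\phi+\Theta)\cdot\nabla(\phi+\Theta)}{4t^2}
-\kappa(2t)^{-1-b}\abs W^p\ee^{p\re\Theta}.
\]
Define
\begin{equation}\label{eq:iteration}
\Theta_0=0,\qquad \Theta_{j+1}(t)=-\ii\int_t^\infty\mathcal M(\Theta_j)(s)\dd s.
\end{equation}
The first iterate is the clock phase,
\[
\Theta_1=\ii\kappa2^{-1-b}\abs W^p\bigl(P(\infty)-P(t)\bigr)+O(t^{-1}).
\]

\begin{lemma}\label{lem:phase}
Let $j\geq1$, $k\geq0$, and $r_0>0$. For $t\geq1$ and $\abs v\geq r_0$,
\[
\abs{\nabla^k\Theta_j}\leq Ct^{-b},\qquad
\abs{\nabla^k\mathcal E[W\ee^{\Theta_j}]}\leq Ct^{-1-jb}\abs W.
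\]
The value $\Theta_j(t,v)$ depends only on the restriction of $W$ to a neighborhood of $v$. If $W=W_*$, then $\Theta_j$ is a function of $t\abs v^2$.
\end{lemma}

\begin{proof}
Take norms on $\{\abs v\geq r_0\}$. All derivatives of $\abs W^p=\ee^{p\re\phi}$ are bounded there, and $t^{-2}\leq t^{-1-b}$. Hence $\norm{\mathcal M(0)}_{C^k}\leq Ct^{-1-b}$, and on bounded subsets of $C^{k+2}$,
\[
\norm{\mathcal M(\Theta)-\mathcal M(\widetilde\Theta)}_{C^k}\leq Ct^{-1-b}\norm{\Theta-\widetilde\Theta}_{C^{k+2}}.
\]
Induction on $j$ gives $\norm{\Theta_j-\Theta_{j-1}}_{C^k}\leq C_{j,k}t^{-jb}$ for all $k$. Both estimates follow, since $\ii\partial_t\Theta_j+\mathcal M(\Theta_j)=\mathcal M(\Theta_j)-\mathcal M(\Theta_{j-1})$. Locality is clear from \eqref{eq:iteration}. Finally, let $W=W_*$. Because $\sigma p=2b$, the expression $t\mathcal M(\Theta)$ is a function of $t\abs v^2$ whenever $\Theta$ is, and the last assertion follows by induction.
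\end{proof}

\subsection{Matching with the self-similar solution}

Fix $j$ with $jb\geq2\gamma$. Fix $m$ with $\gamma<m<2\gamma$, and require $m>1$ if $\gamma>1/2$. Let $a^\sharp=W_*\ee^{\Theta_j}$ be the function obtained from $W_*$.

\begin{lemma}\label{lem:matching}
For $t\abs v^2\geq1$ and $k=0,1,2$,
\begin{equation}\label{eq:matching}
\abs{\nabla^ka^\sharp}\leq C\abs v^{-\sigma-k},\qquad
\abs{\nabla^k(a_*-a^\sharp)}\leq C\abs v^{-\sigma-k}(t\abs v^2)^{k-m}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem:phase} at $\abs v=1$ and scaling. The same lemma shows that $a^\sharp$ has the form \eqref{eq:astar} with some profile $R^\sharp$. Comparing \eqref{eq:dictionary} with Lemma~\ref{lem:similarity} at $\abs v=1$, $t=hr^2$, we find
\[
\frac{\mathcal L_hR^\sharp-\kappa F(R^\sharp)}{R^\sharp}
=4ht\,\frac{\mathcal E[a^\sharp]}{a^\sharp}=O(t^{-jb})=O(r^{-\nu}).
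\]
Both $R$ and $R^\sharp$ are $O(r^{-\sigma})$. Thus $D=R-R^\sharp$ satisfies
\[
\abs{\mathcal L_hD}\leq Cr^{-2b}\abs D+Cr^{-\sigma-\nu}.
\]
Since $a_*$ and $a^\sharp$ have the same limit $W_*$, we have $D/R_+\to0$. Lemma~\ref{lem:integration} with $\mu=2m$ gives $\partial_r^k(\ee^{-\ii hr^2/2}D)=O(r^{k-\sigma-2m})$ for $k\leq2$. Substitution into \eqref{eq:astar} gives the second bound.
\end{proof}

\subsection{The approximate solution}

\begin{proof}[Proof of Proposition~\ref{prop:approximate}]
Let $W=\ee^{-\ii\pi d/4}\widehat u_+$, and choose $r_0>0$ with $W=W_*$ on $\{0<\abs v\leq3r_0\}$. Let $a^{\mathrm{out}}=W\ee^{\Theta_j}$ be the function obtained from $W$. By locality, $a^{\mathrm{out}}=a^\sharp$ for $\abs v<3r_0$. Take a radial $\psi\in C_c^\infty(\{\abs v<2r_0\})$ with $0\leq\psi\leq1$ and $\psi=1$ for $\abs v\leq r_0$. Let $U$ be the function with amplitude
\[
a=\psi a_*+(1-\psi)a^{\mathrm{out}},\qquad t\geq t_0,
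\]
where $t_0\geq\max\{1,r_0^{-2}\}$ is large. The difference $a-a_*$ is bounded, which gives the first estimate in \eqref{eq:U-basic}.

We next estimate the error. With $g=a_*-a^{\mathrm{out}}$, the equation $\mathcal E[a_*]=0$ gives
\[
\begin{aligned}
\mathcal E[a]={}&(1-\psi)\mathcal E[a^{\mathrm{out}}]+\frac{2\nabla\psi\cdot\nabla g+g\Delta\psi}{4t^2}\\
&-\kappa(2t)^{-1-b}\bigl[F(a^{\mathrm{out}}+\psi g)-\psi F(a^{\mathrm{out}}+g)-(1-\psi)F(a^{\mathrm{out}})\bigr].
\end{aligned}
\]
The last two terms are supported in $\{r_0\leq\abs v\leq2r_0\}$. There $\abs{\nabla^kg}\leq Ct^{k-m}$ for $k\leq2$ by \eqref{eq:matching}, and $\abs{a^{\mathrm{out}}}$ is bounded below. For large $t$ the bracket is thus a smooth function of $(\psi,a^{\mathrm{out}},g)$ that vanishes at $g=0$. It is $O(\abs g)$, and its gradient is $O(\abs g+\abs{\nabla g})$. With Lemma~\ref{lem:phase} we obtain
\[
\abs{\mathcal E[a]}+t^{-1}\abs{\nabla\mathcal E[a]}\leq Ct^{-1-m}\ee^{-\abs v}.
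\]
By \eqref{eq:dictionary}, $\norm{\mathcal R}_{H^1}\leq Ct^{-1-m}$ and $\norm{J\mathcal R}_2\leq Ct^{-m}$. These are the required bounds for $\mathcal R$, since $m>1$ when $\gamma>1/2$.

Put $\rho=\abs v+t^{-1/2}$. Proposition~\ref{prop:selfsimilar}(i) and \eqref{eq:astar} give $\abs{a_*}\leq C\rho^{-\sigma}$ and $\abs{\nabla a_*}\leq Ct\rho^{1-\sigma}$. Hence
\begin{equation}\label{eq:majorant}
\langle v\rangle\abs a+t^{-1}\abs{\nabla a}\leq C\rho^{-\sigma}\ee^{-\abs v/2}.
\end{equation}
For $v\neq0$, Lemmas~\ref{lem:phase} and~\ref{lem:matching} show that $a\to W$ and $t^{-1}\nabla a\to0$. Since $\sigma<d/2$, the right side of \eqref{eq:majorant} is bounded by a fixed $L^2$ function and also by $Ct^{d/4}$. This gives \eqref{eq:U-field} for $A=-\ii\nabla$. Dominated convergence, \eqref{eq:dictionary} and \eqref{eq:fourier} give $U\in C_tL^2$ and $\ee^{-\ii t\Delta}U\to u_+$ in $H^1$.

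Finally, let $\gamma>1/2$, so that $m>1$ and $\sigma+1<d/2$. Use \eqref{eq:matching} for $t\abs v^2\geq1$, and $\abs{\nabla a_*}\leq Ct\rho^{1-\sigma}$ otherwise. We get
\[
\abs{\nabla a}\leq C\rho^{-\sigma-1}\ee^{-\abs v/2},\qquad \nabla a(t,v)\to\nabla W(v)\quad(v\neq0).
\]
The same reasoning now gives \eqref{eq:U-field} for $A=J$ and convergence in $\Sigma$.
\end{proof}

\section{Exact solutions with a common final state}\label{sec:exact}

We divide the time axis into geometric intervals and rescale each to a fixed one. The correction $w=u-U$ then solves a recursion whose linear part has an expanding direction.

\subsection{The flow over one period}

Set $L=\ee^{8\pi h}$, $I=[1,L]$, and
\[
(\mathcal Du)(t,x)=L^{1/p}u(Lt,L^{1/2}x),\qquad (\mathcal Sz)(x)=L^{-1/p}z(L^{-1/2}x).
\]
Then $\mathcal Du_*=u_*$, $\norm{\mathcal Du(t)}_2=L^\gamma\norm{u(Lt)}_2$, and $\norm{\mathcal Sz}_2=L^{-\gamma}\norm z_2$. We use the spaces
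\[
X=C(I;L^2)\cap L^q(I;L^{p+2}),\qquad X'=L^1(I;L^2)+L^{q'}(I;L^{(p+2)'}).
\]
Since $q>p+2$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\bigl\lVert\abs w^pD\bigr\rVert_{X'}\leq C\norm w_X^p\norm D_{L^q(I;L^{p+2})}.
\end{equation}
The coefficient $F'(u_*)$ is bounded on $I\times\R^d$. Strichartz estimates on finitely many subintervals therefore show that the solutions of $(\ii\partial_t+\Delta)D=\kappa F'(u_*)D+f$ satisfy
\begin{equation}\label{eq:strichartz}
\norm D_X\leq C\bigl(\norm{D(L)}_2+\norm f_{X'}\bigr).
\end{equation}
Let $\mathcal P$ be the real-linear map $D(L)\mapsto D(1)$ for $f=0$.

\begin{lemma}\label{lem:compact}
The operator $\mathcal P-\ee^{\ii(1-L)\Delta}$ is compact on $L^2$.
\end{lemma}

\begin{proof}
By local smoothing \cite{CS}, $\ee^{\ii t\Delta}$ is bounded from $L^2$ to $L^2(I;H^{1/2}(B))$ for every ball $B$. Its time derivative is bounded into $L^2(I;H^{-2})$. By the Aubin--Lions lemma and the decay of the weight, the map $z\mapsto\langle x\rangle^{-2b}\ee^{\ii(t-1)\Delta}z$ is compact from $L^2$ to $L^2(I\times\R^d)$. Now
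\[
D(1)-\ee^{\ii(1-L)\Delta}D(L)=\ii\kappa\int_1^L\ee^{\ii(1-t)\Delta}F'(u_*)D\dd t.
\]
The right side is the adjoint of that compact map applied to $\ii\kappa\langle x\rangle^{2b}F'(u_*)D$. The latter depends boundedly on $D(L)$, since $\abs{F'(u_*)}\leq C\langle x\rangle^{-2b}$ on $I$.
\end{proof}

\begin{lemma}\label{lem:period}
There is $C>0$ such that for every $0<\eta<1$ there is $\epsilon>0$ with the following properties. Let $\norm{V-u_*}_{L^\infty(I\times\R^d)}\leq\epsilon$.
\begin{enumerate}
\item[(i)] Suppose that $\norm w_X,\norm{\widetilde w}_X\leq\epsilon$ and that $D=\widetilde w-w$ solves
\[
(\ii\partial_t+\Delta)D=\kappa\bigl[F(V+\widetilde w)-F(V+w)\bigr]+f.
\]
Then
\[
\norm D_X\leq C\bigl(\norm{D(L)}_2+\norm f_{X'}\bigr),\qquad
\norm{D(1)-\mathcal PD(L)}_2\leq\eta\norm{D(L)}_2+C\norm f_{X'}.
\]
\item[(ii)] If $\norm z_2+\norm f_{X'}\leq\epsilon/C$, then $(\ii\partial_t+\Delta)w=\kappa[F(V+w)-F(V)]+f$ has a unique solution with $w(L)=z$ and $\norm w_X\leq\epsilon$.
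\end{enumerate}
\end{lemma}

\begin{proof}
The derivative $F'$ is continuous, $\abs{F'(z)}\leq C\abs z^p$, and $u_*$ is bounded on $I\times\R^d$. For every $\eta'>0$ we therefore have $\abs{F'(u_*+z)-F'(u_*)}\leq\eta'+C_{\eta'}\abs z^p$. The mean-value formula and \eqref{eq:holder} give
\[
\norm{F(V+\widetilde w)-F(V+w)-F'(u_*)(\widetilde w-w)}_{X'}
\leq C\bigl(\eta'+C_{\eta'}\epsilon^p\bigr)\norm{\widetilde w-w}_X.
\]
Choose $\eta'$ and then $\epsilon$ small. Part (i) follows from \eqref{eq:strichartz} by absorption, and part (ii) by the contraction principle.
\end{proof}

\subsection{A curve of solutions}

\begin{lemma}\label{lem:curve}
There exist $n_0\in\mathbb N$, $\theta_0>0$, $\varrho>1$, and solutions $u^\theta=U+w^\theta$ on $[L^{n_0},\infty)$, $\abs\theta\leq\theta_0$, with
\begin{equation}\label{eq:decay}
\norm{\mathcal D^nw^\theta}_X\leq C\varrho^{-n},\qquad n\geq n_0.
\end{equation}
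The map $\theta\mapsto w^\theta(L^{n_0})$ is injective and continuous into $L^2$, and $w^\theta(L^{n_0})$ is not even in $x_2$ for $\theta\neq0$.
\end{lemma}

\begin{proof}
Put $U_n=\mathcal D^nU$ and $\mathcal R_n=L^n\mathcal D^n\mathcal R$. By \eqref{eq:U-basic},
\begin{equation}\label{eq:scaled}
\norm{U_n-u_*}_{L^\infty(I\times\R^d)}\leq CL^{-n\sigma/2},\qquad \norm{\mathcal R_n}_{X'}\leq CL^{-n(m-\gamma)}.
\end{equation}
The function $U+w$ is a solution if the pieces $w_n=\mathcal D^nw$ satisfy
\begin{equation}\label{eq:pieces}
(\ii\partial_t+\Delta)w_n=\kappa\bigl[F(U_n+w_n)-F(U_n)\bigr]-\mathcal R_n\ \text{ on }I,\qquad w_n(L)=\mathcal Sz_{n+1},
\end{equation}
where $z_n=w_n(1)$. Let $\mathcal T=\mathcal P\mathcal S$. By Lemma~\ref{lem:period}, for every $\eta>0$ there is $\epsilon_1>0$ such that, for large $n$ and $\norm{z_{n+1}}_2\leq\epsilon_1$, the problem \eqref{eq:pieces} is solvable and its solution satisfies $w_n(1)=\mathcal Tz_{n+1}+\mathcal N_n(z_{n+1})$. Here $\mathcal N_n$ has Lipschitz constant at most $\eta$, and $\norm{\mathcal N_n(0)}_2\leq CL^{-n(m-\gamma)}$. We must therefore solve
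\begin{equation}\label{eq:recursion}
z_n=\mathcal Tz_{n+1}+\mathcal N_n(z_{n+1}),\qquad n\geq n_0.
\end{equation}

By Lemma~\ref{lem:compact}, $\mathcal T$ is a compact perturbation of an operator of norm $L^{-\gamma}<1$. Its complexification thus has only finitely many spectral points outside the open unit disc. Choose
\[
1<\varrho<\min\{L^{\eta_*},L^{m-\gamma}\}
\]
so that none of them has modulus $\varrho$. Let $\Pi_{\mathrm s}$ and $\Pi_{\mathrm u}$ be the spectral projections for the inside and the outside of this circle. They act on the real space $L^2$ and commute with reflection in $x_2$. For some $\vartheta<1$,
\begin{equation}\label{eq:dichotomy}
\norm{\mathcal T^k\Pi_{\mathrm s}}\leq C(\vartheta\varrho)^k,\qquad
\norm{\mathcal T^{-k}\Pi_{\mathrm u}}\leq C(\vartheta/\varrho)^k,\qquad k\geq0,
\end{equation}
where negative powers are taken on the range of $\Pi_{\mathrm u}$. Let $z_*=w_*(1)$. By Proposition~\ref{prop:selfsimilar}(ii),
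\[
z_*=\mathcal T^n\bigl[(\mathcal D^nw_*)(1)\bigr],\qquad \norm{(\mathcal D^nw_*)(1)}_2\leq CL^{-n\eta_*}.
\]
Letting $n\to\infty$ gives $\Pi_{\mathrm s}z_*=0$. So $z_*$ is a nonzero odd vector in the range of $\Pi_{\mathrm u}$.

Consider the equation
\begin{equation}\label{eq:perron}
z_n=\theta\,\mathcal T^{n_0-n}z_*
-\sum_{k=n_0}^{n-1}\mathcal T^{k-n}\Pi_{\mathrm u}\mathcal N_k(z_{k+1})
+\sum_{k=n}^\infty\mathcal T^{k-n}\Pi_{\mathrm s}\mathcal N_k(z_{k+1})
\end{equation}
on the ball of radius $\epsilon_1$ for the norm $\sup_{n\geq n_0}\varrho^{n-n_0}\norm{z_n}_2$. By \eqref{eq:dichotomy}, the right side has Lipschitz constant at most $C\eta$, and its norm at the zero sequence is at most $C(\abs\theta+\varrho^{-n_0})$. The constant does not depend on $\eta$, $\epsilon_1$ or $n_0$. Choose $\eta$ with $C\eta\leq1/2$, then $\epsilon_1$, and then $n_0$ large and $\theta_0$ small. The contraction principle gives a solution that depends continuously on $\theta$.

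This solution satisfies \eqref{eq:recursion} and $\Pi_{\mathrm u}z_{n_0}=\theta z_*$. The latter identity proves injectivity and the assertion on parity. The pieces \eqref{eq:pieces} join continuously to form $w^\theta$. Lemma~\ref{lem:period}(i), applied to the pair $(0,w_n)$, gives \eqref{eq:decay}.
\end{proof}

\subsection{Derivative and weight bounds}

\begin{proof}[Proof of Proposition~\ref{prop:family}]
Take $t_1=L^{n_0}$ and $w=w^\theta$ from Lemma~\ref{lem:curve}. By \eqref{eq:decay}, $\norm{w(t)}_2\leq Ct^{-\gamma}$. It remains to estimate $Aw$, which we do by difference quotients.

For $y\in\R^d$ let $G_y=\ee^{\ii y\cdot A}$. Explicitly,
\[
G_yu=u(t,x+y)\quad(A=-\ii\nabla),\qquad
G_yu=\ee^{\ii y\cdot x-\ii\abs y^2t}u(t,x-2ty)\quad(A=J).
\]
These maps preserve Lebesgue norms and commute with $\ii\partial_t+\Delta$ and with $F$. Moreover, $\mathcal D^nG_y=G_{y_n}\mathcal D^n$, where $y_n=L^{-n/2}y$ in the first case and $y_n=L^{n/2}y$ in the second. Since $\gamma>1/2$ in the second case, there is $\delta>0$ such that in both cases
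\begin{equation}\label{eq:delta}
\delta\leq\min\{\gamma,\epsilon_0\},\qquad L^\delta\leq\varrho^{\min\{p,1\}},\qquad L^{-n\gamma}\abs{y_n}\leq L^{-n\delta}\abs y.
\end{equation}

Let $\widetilde w=G_yw$ and $D=\widetilde w-w$. Then
\[
(\ii\partial_t+\Delta)D=\kappa\bigl[F(U+\widetilde w)-F(U+w)\bigr]+f,
\]
where
\[
f=\kappa\int_0^1\bigl[F'(G_{sy}U+\widetilde w)-F'(G_{sy}U)\bigr]\bigl(\ii y\cdot G_{sy}AU\bigr)\dd s-(G_y-1)\mathcal R.
\]
The bracket in the integral is bounded by $C\abs{\widetilde w}^p$ if $p\leq1$, and by $C(\abs{\widetilde w}^p+\norm U_\infty^{p-1}\abs{\widetilde w})$ if $p>1$. By \eqref{eq:U-field}, the $L^2$ and $L^\infty$ norms of $\mathcal D^n(AU)$ on $I$ are at most $CL^{n\gamma}$. Also $\norm{(G_y-1)\mathcal R}_2\leq\abs y\norm{A\mathcal R}_2$. Hence \eqref{eq:holder}, \eqref{eq:decay} and \eqref{eq:delta} give
\begin{equation}\label{eq:forcing}
\norm{L^n\mathcal D^nf}_{X'}\leq C\abs yL^{n(\gamma-\delta)}.
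\end{equation}

Fix $0<\eta<1$ with $1+2\eta<L^\delta$. Approximate the compact operator of Lemma~\ref{lem:compact} by one of finite rank. This gives finitely many Schwartz functions $\varphi_k$ such that
\[
\norm{\mathcal Pz}_2\leq(1+\eta)\norm z_2+\sum_k\abs{\langle z,\varphi_k\rangle}.
\]
For $D_n=\mathcal D^nD=(G_{y_n}-1)w_n$, moving $G_{y_n}-1$ onto $\varphi_k$ gives $\abs{\langle D_n(L),\varphi_k\rangle}\leq C\abs{y_n}$.

For large $n$, independently of $y$, Lemma~\ref{lem:period}(i) applies to $w_n$ and $G_{y_n}w_n$ with this $\eta$. Put $d_n=\norm{D(L^n)}_2$, so that $\norm{D_n(1)}_2=L^{n\gamma}d_n$ and $\norm{D_n(L)}_2=L^{n\gamma}d_{n+1}$. Using \eqref{eq:delta} and \eqref{eq:forcing}, we obtain
\[
d_n\leq(1+2\eta)d_{n+1}+C\abs yL^{-n\delta}.
\]
We already know that $d_n\leq2\norm{w(L^n)}_2\leq CL^{-n\gamma}$, so $(1+2\eta)^nd_n\to0$. Iteration therefore gives $d_n\leq C\abs yL^{-n\delta}$. The first estimate of Lemma~\ref{lem:period}(i) extends this to
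\[
\norm{(G_y-1)w(t)}_2\leq C\abs y\,t^{-\delta}
\]
for all large $t$ and all $y$. Letting $y\to0$ shows that $Aw(t)\in L^2$ and $\norm{Aw(t)}_2\leq Ct^{-\delta}$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Take $c_*$ and $\beta$ from \eqref{eq:Wstar}. For an admissible $u_+$, Propositions~\ref{prop:approximate} and~\ref{prop:family} with $A=-\ii\nabla$ give solutions $u^\theta=U+w^\theta$ with
\[
\norm{\ee^{-\ii t\Delta}u^\theta(t)-u_+}_{H^1}
\leq\norm{\ee^{-\ii t\Delta}U(t)-u_+}_{H^1}+\norm{w^\theta(t)}_{H^1}\longrightarrow0.
\]
They belong to $H^1$ at large times and hence extend to $C(\R;H^1)$. The flow from time $t_1$ to time $0$ is a homeomorphism of $L^2$, so $\theta\mapsto u^\theta(0)$ is continuous and injective. If $u_+$ and $u^\theta(0)$ are radial, then so are $U$ and $w^\theta(t_1)$, and Proposition~\ref{prop:family} forces $\theta=0$.
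\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sigma}]
Now $\gamma>1/2$, and the same propositions apply with $A=J$. Since $\norm{x\ee^{-\ii t\Delta}w^\theta}_2=\norm{Jw^\theta}_2\to0$, the convergence holds in $\Sigma$. At large times $xu^\theta=Ju^\theta-2\ii t\nabla u^\theta\in L^2$, and therefore $u^\theta\in C(\R;\Sigma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
Finite sums $g=\sum_k\ee^{c_k}\mathbf 1_{E_k}$, where $c_k\in\C$ and the $E_k$ are disjoint closed cubes not containing zero, are dense in $L^2(\langle\xi\rangle^2\dd\xi)$. Given such a $g$, use a smooth partition of unity to join the following functions into a single $\phi$: the constant $c_k$ on $E_k$, the function $\log c_*+(-\sigma+\ii\beta)\log\abs\xi$ in a small ball, the function $-\abs\xi$ outside a large ball, and a constant $-M$ elsewhere. Then $\ee^\phi$ is the Fourier transform of an admissible state, and it equals $g$ on the cubes. By convexity, $\abs{\ee^\phi}$ is at most the corresponding average of the moduli of the exponentials of the pieces. Hence $\ee^\phi$ is arbitrarily close to $g$ if the transition regions around the cubes are thin, the first ball is small, the second is large, and finally $M$ is large. This proves density.

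The scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the equation and maps solutions with a common scattering state to solutions with a common scattering state. It multiplies $\norm{u(0)}_2$, $\norm{\nabla u(0)}_2$ and $\norm{xu(0)}_2$ by $\lambda^{2\gamma}$, $\lambda^{2\gamma+1}$ and $\lambda^{2\gamma-1}$, respectively. Apply it to two of the solutions $u^\theta$ and let $\lambda\to0$.
\end{proof}

\end{document}
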